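\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dotp}[1]{\left\langle #1\right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Nonnegative smooth functions are sums of squares of $C^k$ functions exactly in Hilbert's three cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fefferman and Phong proved that a nonnegative smooth function is a sum of squares of $C^{1,1}$ functions. More regularity is known to be available on the line, and is known to be unavailable in four or more variables. We settle the dimensions in between. Every nonnegative $C^\infty$ function on $\R^n$ is a finite sum of squares of $C^k$ functions if and only if $n=1$, $k=1$, or $(n,k)=(2,2)$. These are the three cases of Hilbert's 1888 theorem on polynomials. On the positive side, we show that every nonnegative $C^4$ function on the plane is a sum of boundedly many squares of $C^2$ functions. On the negative side, we construct a smooth function of three variables with no $C^2$ decomposition, and a smooth function of two variables with no $C^{2,\alpha}$ decomposition for any $\alpha>1/2$. The main tool is the ravine, a manifold across which a function grows quadratically and along which its fourth-order behavior is concentrated.
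\end{abstract}

\section{Introduction}

A classical theorem of Hilbert \cite{hilbert} lists the pairs $(n,k)$ for which every nonnegative polynomial of degree $2k$ in $n$ variables is a sum of squares of polynomials: $n=1$, $k=1$, and $(n,k)=(2,2)$. The analogous question for smooth functions grew out of the work of Fefferman and Phong \cite{fp} on pseudodifferential operators.

\begin{quote}
For which $n$ and $k$ is every nonnegative $C^\infty$ function on $\R^n$ a finite sum of squares of $C^k$ functions?
\end{quote}

The answer is positive for $k=1$ \cite{fp} and for $n=1$ \cite{bony}. It is negative for $n\ge4$, $k\geq 2$ and for $n=3$, $k\ge 3$ \cite{bbcp}. These negative results rest on the fact that the leading Taylor form at a zero need not be a sum of squares. That obstruction is absent in the remaining cases, namely $n=2$, $k\ge 2$ and $(n,k)=(3,2)$, because nonnegative binary forms and nonnegative ternary quartic forms are sums of squares. For $(n,k)=(2,2)$, Bony \cite{bony} obtained a decomposition under the extra hypothesis that $\nabla^4f$ vanishes wherever $f$ and $\nabla^2f$ do. To our knowledge, all of the remaining cases have been open since these works. Our main theorem decides them.

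\begin{theorem}[Hilbert's theorem for smooth functions]\label{thm:main}
Fix integers $n,k\ge1$. Every nonnegative $C^\infty$ function on $\R^n$ is a finite sum of squares of $C^k$ functions if and only if $n=1$, $k=1$, or $(n,k)=(2,2)$.
\end{theorem}

A small experiment shows what is at stake. The quartic $(x^2+y^2)^2$ is a single square, and it is also equal to $(x^2-y^2)^2+(2xy)^2$. For small $\delta>0$, consider the two perturbations
\begin{equation}\label{eqn:two}
(x^2+y^2-\delta z)^2\qquad\text{and}\qquad (x^2-y^2-\delta z)^2+4x^2y^2 .
\end{equation}
Each grows quadratically in the $z$ direction away from a paraboloid, which is elliptic for the first function and hyperbolic for the second. We will see that the shape of the paraboloid dictates the second derivatives of any decomposition, however small $\delta$ may be. The two functions in \eqref{eqn:two} are therefore close, while their decompositions are far apart.

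The paraboloids are \emph{ravines}, in the terminology of Davis, Drusvyatskiy, and Jiang \cite{ddj}. Those authors studied gradient descent near a minimizer with fourth-order growth. Their key idea is to split the objective into a normal part, which is quadratic in the distance to a ravine, and a tangent part, which lives on the ravine and carries all of the degeneracy. The two parts are then handled by different means. We apply this idea to a different task. The normal part is a perfect square and depends stably on the function, so that every possible instability comes from the tangent part. In the plane, ravines are curves, and we show that the tangent part is stable too. In three dimensions, ravines are surfaces, and \eqref{eqn:two} shows that it is not. This leads to the following two groups of results.

\paragraph{Decompositions in the plane.}
The exceptional case of Theorem~\ref{thm:main} holds with only four derivatives and with a norm estimate.

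\begin{theorem}[The planar case]\label{thm:plane}
There are absolute constants $N$ and $C$ such that every nonnegative function $f\in C^4(\R^2)$ can be written as $f=g_1^2+\dots+g_N^2$ with $g_i\in C^2(\R^2)$. If $\|f\|_{C^4}$ is finite, one can arrange that $\|g_i\|_{C^2}\le C\|f\|_{C^4}^{1/2}$.
\end{theorem}

The class $C^4$ cannot be replaced by $C^{3,1}$, as the function $\max\{x,0\}^4$ shows. The difficulty in the proof is that $f$ may vanish to order exactly four on an arbitrary closed subset of a line, with many ravines in the gaps. This is the situation excluded by Bony's hypothesis. Here the second derivatives of the $g_i$ must converge to \emph{nonzero} limits, so it is not enough to bound local decompositions. They must also be aligned with one another.

\paragraph{Counterexamples.}
Alternating the two functions \eqref{eqn:two} along the $z$-axis produces a nonnegative $C^\infty$ function on $\R^3$ that is not a sum of squares of $C^2$ functions (Theorem~\ref{thm:space}). In the plane, we construct a nonnegative $C^\infty$ function that is not a sum of squares of $C^{2,\alpha}$ functions for any $\alpha>1/2$ (Theorem~\ref{thm:holder}), which is more than Theorem~\ref{thm:main} requires. We do not decide the H\"older exponents $\alpha\in(0,1/2]$ in the plane, and we make no attempt to optimize $N$.

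\subsection{Related literature.}

\paragraph{Sums of squares of smooth functions.}
Glaeser \cite{glaeser} showed that the square root of a nonnegative smooth function may fail to be $C^2$, even if the function is flat at its zeros. Fefferman and Phong \cite{fp} showed that a nonnegative $C^{3,1}$ function is a sum of boundedly many squares of $C^{1,1}$ functions; see also \cite{guan,tataru}. The works closest to ours are those of Bony \cite{bony} and of Bony, Broglia, Colombini, and Pernazza \cite{bbcp}. Besides the conditional planar result, \cite{bony} proves that a nonnegative $C^{2k}$ function on an interval is a sum of two squares of $C^k$ functions. Korobenko and Sawyer \cite{ks} and MacDonald \cite{macdonald} study decompositions in H\"older classes. Marteau-Ferey, Bach, and Rudi \cite{mbr}, motivated by global optimization, treat functions whose Hessian is nondegenerate normal to the zero set.

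\paragraph{Ravines.}
The ravines of \cite{ddj} are built from the Morse lemma with parameters \cite[Lemma C.6.1]{hormander3}. They have since been used to analyze overparameterized Gaussian mixtures \cite{wcf}. The same splitting is also the inductive step of Fefferman and Phong, who use it to bound a decomposition. Our use of it differs in that we follow the ravine under perturbation in order to \emph{prescribe} the decomposition (Proposition~\ref{prop:ravine}). Coverings by balls of slowly varying radius are standard \cite[Section 1.4]{hormander1}, and the idea of enlarging the Fefferman--Phong balls to gain continuity of second derivatives appears in \cite{bony}.

\paragraph{Polynomial obstructions.}
Rescaling a polynomial that is not a sum of squares is the method of \cite{bbcp}. Our planar example applies it, with unequal weights, to a sextic of Stengle \cite{stengle}. The example cannot be analytic, since nonnegative analytic germs in the plane are sums of two analytic squares \cite{br}. Our three-dimensional example uses no polynomial obstruction: all of its building blocks are sums of squares of polynomials.

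\section{Notation and preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:technical}, the dimension $n$ is $1$ or $2$, and $C$ denotes an absolute constant that may change from line to line. We write $B(x,r)$ for an open ball, and set $B_r=B(0,r)$ and $\|G\|_{C^k(U)}=\max_{i\le k}\sup_U\|\nabla^iG\|$. We regard $\R^m$ as a subspace of $\R^{m'}$ for $m'>m$ by appending zeros.

\begin{definition}[Root]
{\rm A \emph{root} of a function $f$ on an open set $U$ is a $C^2$ map $G\colon U\to\R^N$ with $\|G\|^2=f$ on $U$.}
\end{definition}

We adopt one convention throughout. Whenever a statement produces a root, it also asserts that the number $N$ of components is bounded in terms of the number of components of the maps given in that statement, and of nothing else.

For $s>0$, define the rescaled function and the scaled size of a $2$-jet by
$$f_{x,s}(y)=s^{-4}f(x+sy),\qquad [H]_{z,s}=\max_{0\le i\le2}s^{i-2}\|\nabla^iH(z)\| .$$
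If $G$ is a root of $f$, then $s^{-2}G(x+s\,\cdot)$ is a root of $f_{x,s}$, and its $C^2(B_r)$ norm equals the supremum of $[G]_{z,s}$ over $z\in B(x,rs)$.

For a nonnegative $C^4$ function $f$, define the \emph{degenerate set} and the \emph{local scale}
$$D(f)=\{x: f(x)=0,\ \nabla^2f(x)=0\},\qquad \rho_f(x)=\max_{0\le i\le3}\|\nabla^if(x)\|^{1/(4-i)}.$$
Nonnegativity forces $\nabla f$ and $\nabla^3f$ to vanish on $D(f)$, so $D(f)$ is the zero set of $\rho_f$. The local scale of $f_{x,s}$ at $y$ is $\rho_f(x+sy)/s$. For $p\in D(f)$, let $q_p(y)=\frac1{24}\nabla^4f(p)[y,y,y,y]$, which is a nonnegative quartic form. By Taylor's theorem, if $p_j\in D(f)$ converge to $p$ and $s_j\downarrow0$, then
\begin{equation}\label{eqn:blowup}
f_{p_j,s_j}\to q_p\qquad\text{in $C^4$ on bounded sets.}
\end{equation}

We will use Hilbert's theorem in the following form.

\begin{theorem}[Hilbert \cite{hilbert}]\label{thm:hilbert}
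Every nonnegative polynomial of degree at most four in at most two variables equals $\|H\|^2$ for a polynomial map $H$ of degree at most two with values in $\R^3$.
\end{theorem}

A \emph{quadratic map} is a map whose components are homogeneous quadratic forms. A quartic form is \emph{pure} if it equals $c\ell^4$, where $c\ge0$ and $\ell$ is a linear form of norm one.

\begin{lemma}[Quartic forms]\label{lem:forms}
The following hold.
\begin{enumerate}
\item\label{it:unique} If $H$ is a polynomial map of degree at most two and $\|H\|^2=c\,\ell(\cdot-a)^4$, then $H=\sqrt c\,\ell(\cdot-a)^2e$ for a unit vector $e$.
\item\label{it:invariant} If $Q$ is a quadratic map and $a\in D(\|Q\|^2)$, then $\nabla^2Q[a,\cdot]=0$ and $Q(\cdot+a)=Q$. If moreover $a\ne0$, then $\|Q\|^2$ is pure.
\end{enumerate}
\end{lemma}
\begin{proof}
In Item~\ref{it:unique}, each component of $H$ is bounded by $\sqrt c\,\ell(\cdot-a)^2$, and hence is a constant multiple of $\ell(\cdot-a)^2$. In Item~\ref{it:invariant}, we have $Q(a)=0$, so the Hessian of $\|Q\|^2$ at $a$ is $2\nabla Q(a)^\top\nabla Q(a)$. Thus $\nabla^2Q[a,\cdot]=\nabla Q(a)=0$, and $Q$ is constant along lines parallel to $a$. If $a\neq0$, then $Q$ depends on at most one linear coordinate, because $n\le2$.
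\end{proof}

The next lemma selects the second derivatives of the root on the degenerate set. Its analogue in three variables is false.

\begin{lemma}[Continuous models]\label{lem:models}
Let $f\in C^4(\R^n)$ be nonnegative. There are quadratic maps $Q_p\colon\R^n\to\R^3$, depending continuously on $p\in D(f)$, such that $\|Q_p\|^2=q_p$ and
\begin{equation}\label{eqn:secant}
\nabla^2Q_p[p'-p,\cdot]=o(\|p'-p\|)\qquad\text{as $p'\to p$ in $D(f)$.}
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathbf m(y)$ be the vector of quadratic monomials. By Theorem~\ref{thm:hilbert}, we may write $q_p=\dotp{\Gamma_p\mathbf m,\mathbf m}$ with $\Gamma_p$ positive semidefinite. Choose any such Gram matrix $\Gamma_p$ and set $Q_p=\Gamma_p^{1/2}\mathbf m$.

Let $p_j\to p$ in $D(f)\setminus\{p\}$. Put $s_j=\|p_j-p\|$, and pass to a subsequence along which $(p_j-p)/s_j$ converges to a unit vector $a$. Since $f_{p,s_j}\to q_p$, we have $a\in D(q_p)$. Item~\ref{it:invariant} of Lemma~\ref{lem:forms} gives $\nabla^2Q_p[a,\cdot]=0$, which proves \eqref{eqn:secant}. It also shows that $q_p$ is pure, so by Item~\ref{it:unique} it has only one positive semidefinite Gram matrix. The matrices $\Gamma_{p_j}$ are bounded, and their limit points are positive semidefinite Gram matrices of $q_p$. Hence $\Gamma_{p_j}\to\Gamma_p$ and $Q_{p_j}\to Q_p$.
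\end{proof}

Finally, we need to patch local roots together. Multiplying them by cutoffs and listing them side by side would create second derivatives of order one. The following lemma, proved in Section~\ref{sec:glue}, only pays for the \emph{differences} between local roots.

\begin{lemma}[Gluing]\label{lem:glue}
Let $s\colon\R^n\to[0,\infty)$ be $1$-Lipschitz and positive on an open set $W$. Suppose that for each $x\in W$ we are given a root $G_x$ of $f$ on the \emph{cell} $\cB_x=B(x,s(x)/4)$, with values in $\R^N$. Then $f$ has a root $G$ on $W$ such that
$$[G-H]_{z,s(z)}\le C\sup\left\{[G_x-H]_{z,s(z)}\ :\ x\in W,\ z\in\cB_x\right\}$$
for every $z\in W$ and every map $H$ into $\R^N$ that is $C^2$ near $z$.
\end{lemma}

We will often use that $\frac34s(x)\le s(z)\le\frac54s(x)$ for $z\in\cB_x$.

\section{Ravines and stable roots}

In this section, we show that away from the degenerate set, a given root survives small perturbations of the function, provided that the same is true along the ravine.

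\begin{definition}[Stability]
{\rm A real analytic map $H$ is \emph{stable at} a point $z$ if the following holds. Whenever nonnegative $C^4$ functions $f_j$ converge to $\|H\|^2$ in $C^4$ on a neighborhood of $z$, there is a ball around $z$ on which, for all large $j$, the functions $f_j$ have roots $G_j$ that converge to $H$ in $C^2$.}
\end{definition}

For $d\in\{0,1\}$, we consider the statement
\begin{equation*}
\text{every real analytic map on an open subset of $\R^d$ is stable at every point.}\tag{$S_d$}
\end{equation*}
The statement $(S_0)$ is trivial: write the vector $H$ as $\|H\|e$ with $\|e\|=1$, and take $G_j=\sqrt{f_j}\,e$.

\subsection{Ravines persist under perturbation}

We use coordinates $(u,v)\in\R^{n-1}\times\R$. As for the Morse ravine of \cite{ddj}, the ravine is the set on which the derivative in the normal direction $v$ vanishes.

\begin{lemma}[Persistence of the ravine]\label{lem:persist}
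Let $f$ be analytic near $0$ with $\partial_vf(0)=0$ and $\partial_v^2f(0)>0$, and let $f_j\to f$ in $C^4$ near $0$. On a fixed neighborhood of the origin and for large $j$, the set $\{\partial_vf_j=0\}$ is the graph of a $C^3$ function $v_j(u)$, and
\begin{equation}\label{eqn:split}
f_j(u,v_j(u)+t)=\tau_j(u)+t^2\beta_j(u,t).
\end{equation}
Moreover, $v_j\to v_\infty$ in $C^3$, $\tau_j\to\tau$ in $C^4$, and $\beta_j\to\beta$ in $C^2$, where $v_\infty,\tau,\beta$ are the corresponding analytic functions for $f$.
\end{lemma}
\begin{proof}
Choose $a,b>0$ so that $\partial_v^2f>0$ on the box $|u|\le b$, $|v|\le 2a$, and so that $\partial_vf(u,-a)<0<\partial_vf(u,a)$ for $|u|\le b$. The same inequalities hold for $f_j$ when $j$ is large. Hence $\partial_vf_j(u,\cdot)$ has a unique zero $v_j(u)\in(-a,a)$, and $v_j\to v_\infty$ uniformly. The implicit function theorem gives $v_j'=-(\partial_u\partial_vf_j/\partial_v^2f_j)(u,v_j(u))$. Differentiating this identity twice yields convergence in $C^3$.

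Set $\tau_j(u)=f_j(u,v_j(u))$. Since $\partial_vf_j$ vanishes on the ravine, we have $\tau_j'(u)=\partial_uf_j(u,v_j(u))$. The right side is $C^3$ and converges in $C^3$, so the tangent part $\tau_j$ loses no derivative. Finally, Taylor's formula gives \eqref{eqn:split} for $|t|\le a$, with
$$\beta_j(u,t)=\int_0^1(1-\theta)\,\partial_v^2f_j(u,v_j(u)+\theta t)\,d\theta .$$
These functions converge in $C^2$.
\end{proof}

\subsection{Stability away from the degenerate set}

\begin{proposition}[Reduction to the ravine]\label{prop:ravine}
Suppose that $(S_{n-1})$ holds. Then every analytic map $H$ on an open subset of $\R^n$ is stable at every point $z\notin D(\|H\|^2)$.
\end{proposition}
\begin{proof}
We may assume that $z=0$ and that $H$ has at least two components. Let $f_j\to f=\|H\|^2$. If $H(0)\ne0$, take $G_j=\sqrt{f_j/f}\,H$. Otherwise, $\nabla^2f(0)=2\nabla H(0)^\top\nabla H(0)$ is nonzero, and we may choose coordinates with $\partial_vH(0)\neq0$. Then Lemma~\ref{lem:persist} applies.

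We first split $H$ along the ravine of $f$. Put $K(u,t)=H(u,v_\infty(u)+t)$. The ravine equation says that $K(u,0)$ is orthogonal to the nonzero vector $\partial_tK(u,0)$. By the Gram--Schmidt process, there are orthogonal matrices $O(u)$, analytic in $u$, that send $\partial_tK(u,0)$ to a positive multiple of the first basis vector. The first component of $O(u)K(u,t)$ then vanishes at $t=0$, and the other components have zero $t$-derivative at $t=0$. Therefore
$$O(u)K(u,t)=\bigl(tA(u,t),\ V(u)+t^2Y(u,t)\bigr),$$
where $A,V,Y$ are analytic and $A>0$ near the origin. Taking squared norms gives
$$\tau=\|V\|^2,\qquad \beta=A^2+2\dotp{V,Y}+t^2\|Y\|^2 .$$

The tangent parts $\tau_j$ are nonnegative and converge to $\|V\|^2$ in $C^4$. By $(S_{n-1})$, they have roots $V_j$ that converge to $V$ in $C^2$ near $u=0$. The normal part can absorb the resulting change. Indeed, the functions
$$A_j=\left(\beta_j-2\dotp{V_j,Y}-t^2\|Y\|^2\right)^{1/2}$$
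are well defined near the origin for large $j$, and they converge to $A$ in $C^2$. Extend $O(u)$ by the identity on any appended coordinates, and set
$$G_j(u,v)=O(u)^\top\bigl(tA_j(u,t),\ V_j(u)+t^2Y(u,t)\bigr),\qquad t=v-v_j(u).$$
Then $\|G_j\|^2=\tau_j+t^2\beta_j=f_j$, and $G_j\to H$ in $C^2$ near the origin.
\end{proof}

\begin{corollary}[Stability on compact sets]\label{cor:compact}
Suppose that $(S_{n-1})$ holds. Let $H$ be analytic near a compact set $K\subset\R^n$ that is disjoint from $D(\|H\|^2)$. If nonnegative functions $f_j$ converge to $\|H\|^2$ in $C^4$ near $K$, then for large $j$ they have roots on a fixed neighborhood of $K$ that converge to $H$ in $C^2$.
\end{corollary}
\begin{proof}
Cover $K$ by finitely many of the balls provided by Proposition~\ref{prop:ravine}. Choose a constant $s\le1$ and a neighborhood $W$ of $K$ so that each ball $B(x,s/4)$ with $x\in W$ lies in one of them. Now apply Lemma~\ref{lem:glue}.
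\end{proof}

\section{The main decomposition theorem}

We now turn to the degenerate set. Theorem~\ref{thm:plane} will follow from the next result.

\begin{theorem}[Bounded roots]\label{thm:roots}
Let $n\in\{1,2\}$. Every nonnegative $C^4$ function $f$ on $\R^n$ with $\|f\|_{C^4(\R^n)}<\infty$ has a root $G$ on $\R^n$ with $\|G\|_{C^2(\R^n)}\le C\|f\|_{C^4(\R^n)}^{1/2}$.
\end{theorem}

\subsection{Key ingredients}

By \eqref{eqn:blowup}, a function resembles a quartic form near each of its degenerate points. If that form is pure, it is degenerate along a whole line, and Corollary~\ref{cor:compact} does not apply there. The first lemma closes this gap. It requires that the approximating functions have no degenerate points, but it imposes no quantitative condition on how close they come to having one.

\begin{lemma}[Roots near a quartic form]\label{lem:quartic}
Suppose that $(S_{n-1})$ holds. Let $Q$ be a quadratic map, let $U\subset\R^n$ be bounded and open, and let $K\subset U$ be compact. Assume that $q=\|Q\|^2$ is pure or that $0\notin K$. If nonnegative functions $f_j$ with $D(f_j)=\emptyset$ converge to $q$ in $C^4(U)$, then for large $j$ they have roots on a fixed neighborhood of $K$ that converge to $Q$ in $C^2$.
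\end{lemma}

The second lemma carries the induction from the line to the plane.

\begin{lemma}[Stability on the line]\label{lem:line}
If Theorem~\ref{thm:roots} holds for $n=1$, then $(S_1)$ holds.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:technical}.

\subsection{Proof of Theorem~\ref{thm:roots}}

It suffices to prove the theorem in dimension $n$ under the assumption $(S_{n-1})$. Indeed, $(S_0)$ then gives the case $n=1$, Lemma~\ref{lem:line} gives $(S_1)$, and $(S_1)$ gives the case $n=2$.

By homogeneity, assume $\|f\|_{C^4}\le1$. Let $D=D(f)$, $\Omega=\R^n\setminus D$, and $s(x)=\min\{1,\dist(x,D)\}$. Let $Q_p$ be the maps from Lemma~\ref{lem:models}. If $s(x)<1$, choose a nearest point $p(x)\in D$ and define the model $M_x=Q_{p(x)}(\cdot-p(x))$. If $s(x)=1$, set $M_x=0$. In both cases, $[M_x]_{z,s(x)}\le C$ for $z\in\cB_x$. For $x\in\Omega$, let
$$E(x)=\inf_{G}\ \sup_{z\in\cB_x}[G-M_x]_{z,s(x)},$$
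where $G$ ranges over the roots of $f$ on $\cB_x$ with values in $\R^N$. Here $N$ is the bound furnished by Lemma~\ref{lem:quartic} for maps $Q$ with three components.

\paragraph{Step 1: the error is bounded.}
Lemma~\ref{lem:quartic} with $Q=0$ shows that there is an absolute $\delta>0$ with the following property. Every nonnegative $F$ with $D(F)=\emptyset$ and $\|F\|_{C^4(B_1)}\le\delta$ has a root on $B_{1/4}$ of $C^2$ norm at most one. Otherwise, a sequence of counterexamples would contradict the lemma. Now $f_{x,s(x)}$ has no degenerate point in $B_1$. Its $C^4(B_1)$ norm is at most $C$, trivially if $s(x)=1$, and by Taylor's theorem at $p(x)$ if $s(x)<1$. Applying the property to a fixed multiple of $f_{x,s(x)}$ gives $E(x)\le C$.

\paragraph{Step 2: the error vanishes at $D$.}
Let $x_j\in\Omega$ converge to $p\in D$, and put $s_j=s(x_j)$ and $p_j=p(x_j)$. Pass to a subsequence along which the unit vectors $a_j=(x_j-p_j)/s_j$ converge to some $a$. The functions $f_{p_j,s_j}$ converge to $q_p$ by \eqref{eqn:blowup}, and they have no degenerate points in $B(a_j,1)$. Apply Lemma~\ref{lem:quartic} with $Q=Q_p$, $U=B(a,3/4)$, and $K$ the closure of $B(a,1/3)$. We obtain roots of $f_{p_j,s_j}$ on $B(a_j,1/4)$ whose $C^2$ distance to $Q_p$ tends to zero. In these coordinates, the model $M_{x_j}$ is $Q_{p_j}$, which converges to $Q_p$. We conclude that $E(x)\to0$ as $x\to p$.

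\paragraph{Step 3: neighboring models agree.}
Let $z_j\in\Omega$ converge to $p\in D$, let $z_j\in\cB_{x_j}$, and put $s_j=s(z_j)$. The vectors $a_j=(p(x_j)-p(z_j))/s_j$ are bounded, and they are degenerate points of $f_{p(z_j),s_j}$. By \eqref{eqn:blowup}, any limit point $a$ lies in $D(q_p)$, so $Q_p(\cdot-a)=Q_p$ by Lemma~\ref{lem:forms}. After rescaling around $p(z_j)$, the models $M_{x_j}$ and $M_{z_j}$ become $Q_{p(x_j)}(\cdot-a_j)$ and $Q_{p(z_j)}$. Both converge to $Q_p$. Hence $[M_{x_j}-M_{z_j}]_{z_j,s_j}\to0$.

\paragraph{Step 4: gluing.}
For each $x\in\Omega$, choose a root $G_x$ that attains $E(x)$ to within $s(x)$. Let $G$ be the root on $\Omega$ given by Lemma~\ref{lem:glue}, and extend it by zero on $D$. Taking $H=0$ in that lemma and using Step 1 gives $[G]_{z,s(z)}\le C$ on $\Omega$. In particular, $G$ is $C^1$ on $\R^n$ with $\nabla G=0$ on $D$, and $\|G\|_{C^2(\Omega)}\le C$. Taking $H=M_z$ and using Steps 2 and 3 gives
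\begin{equation}\label{eqn:jet}
[G-M_z]_{z,s(z)}\to0\qquad\text{as $z\to p\in D$ with $z\in\Omega$.}
\end{equation}

It remains to show that $G$ is $C^2$ at each $p\in D$. Write $p(z)=z$ for $z\in D$. As $z\to p$, we have $s(z)\le\|z-p\|$ and $\|p(z)-p\|\le2\|z-p\|$. Using \eqref{eqn:jet} and the continuity of $Q_p$, and then \eqref{eqn:secant}, we obtain
$$\nabla G(z)=\nabla^2Q_p[z-p(z),\cdot]+o(\|z-p\|)=\nabla^2Q_p[z-p,\cdot]+o(\|z-p\|).$$
Thus $\nabla^2G(p)$ exists and equals $\nabla^2Q_p$, which has norm at most $C$. Finally, $\nabla^2G(z)\to\nabla^2Q_p$ as $z\to p$. This follows from Lemma~\ref{lem:models} for $z\in D$, and from that lemma together with \eqref{eqn:jet} for $z\in\Omega$. \qed

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
If $\|f\|_{C^4}$ is finite, this is Theorem~\ref{thm:roots}. In general, multiplying $f$ by nonnegative cutoffs and applying Theorem~\ref{thm:roots} gives a root on every unit ball. Lemma~\ref{lem:glue} with $s\equiv1$ then gives a root on $\R^2$.
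\end{proof}

\section{Proof of technical lemmas}\label{sec:technical}

\subsection{Proof of Lemma~\ref{lem:glue}}\label{sec:glue}

Choose a maximal family of points $x_\nu\in W$ for which the balls $B(x_\nu,s_\nu/40)$ are disjoint, where $s_\nu=s(x_\nu)$. By maximality, each $z\in W$ satisfies $\|z-x_\nu\|<(s(z)+s_\nu)/40$ for some $\nu$. Since $s$ is $1$-Lipschitz, this implies $\|z-x_\nu\|<s_\nu/8$.

If two cells $\cB_{x_\nu}$ and $\cB_{x_\mu}$ meet, then $3/5\le s_\mu/s_\nu\le5/3$. Comparing volumes shows that each cell meets at most $C$ others. We can therefore color the cells with at most $C$ colors so that cells of the same color are disjoint.

Fix a smooth function $\varphi$ that is compactly supported in $B_{1/4}$ and equals one on $B_{1/8}$. On $W$, set
$$\varphi_\nu=\varphi\Bigl(\frac{\cdot-x_\nu}{s_\nu}\Bigr),\qquad \psi_\nu=\varphi_\nu\Big/\Bigl(\sum_\mu\varphi_\mu^2\Bigr)^{1/2}.$$
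Then $\sum_\nu\psi_\nu^2=1$ and $\|\nabla^i\psi_\nu(z)\|\le Cs(z)^{-i}$ for $i\le2$. Writing $G_\nu=G_{x_\nu}$, the formula for the variance of a random vector gives
\begin{equation}\label{eqn:variance}
f=\sum_\nu\psi_\nu^2\|G_\nu\|^2=\Bigl\|\sum_\nu\psi_\nu^2G_\nu\Bigr\|^2+\sum_{\{\nu,\mu\}}\|\psi_\nu\psi_\mu(G_\nu-G_\mu)\|^2 ,
\end{equation}
where the last sum runs over unordered pairs.

Let the first $N$ components of $G$ be $\sum_\nu\psi_\nu^2G_\nu$. For each unordered pair of distinct colors, append the block $\sum\psi_\nu\psi_\mu(G_\nu-G_\mu)$, where $\nu$ runs over one color and $\mu$ over the other. The terms within a block have disjoint supports, so $\|G\|^2=f$ by \eqref{eqn:variance}. The blocks of $G-H$ are
$$\sum_\nu\psi_\nu^2(G_\nu-H)\qquad\text{and}\qquad\sum\psi_\nu\psi_\mu\bigl((G_\nu-H)-(G_\mu-H)\bigr).$$
The claimed estimate now follows from the Leibniz rule. \qed

\subsection{Proof of Lemma~\ref{lem:quartic}}

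If $q$ is not pure, then $D(q)\subset\{0\}$ by Lemma~\ref{lem:forms}, and Corollary~\ref{cor:compact} applies. Assume therefore that $q=c\ell^4$ and $Q=\sqrt c\,\ell^2e$, with $e$ a unit vector in $\R^m$ and $m\ge3$. Let $\partial$ denote differentiation along the unit vector $\nabla\ell$.

The plan is to cover $K$ by cells of an intermediate size. They will be small enough that $f_j$ is quantitatively nondegenerate on each of them, and yet large enough that $f_j$ is close to a translate of $q$. A parameter $\eta\in(0,1)$ measures both properties.

\paragraph{Step 1: polynomials close to a translate of $q$.}
For a polynomial $P$ of degree at most four with quartic part $q$, set
$$M_P(y)=\sqrt c\,\Bigl(\ell(y)+\frac{\partial^3P(0)}{24c}\Bigr)^2e,$$
with $M_P=0$ if $c=0$. Note that $M_P=Q(\cdot-a)$ when $P=q(\cdot-a)$. Let $\mathcal P_\eta$ be the set of such polynomials that are nonnegative on $\R^n$ and satisfy $\rho_P(a)\le2\eta$ for some $a$ with $\|a\|\le2$. Define
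$$\omega(\eta)=\sup_{P\in\mathcal P_\eta}\ \inf_H\|H-M_P\|_{C^2(B_1)},$$
where $H$ ranges over the polynomial maps into $\R^m$ of degree at most two with $\|H\|^2=P$. Such maps exist by Theorem~\ref{thm:hilbert}.

We claim that $\omega(\eta)\to0$ as $\eta\to0$. Take $\eta_i\to0$ and $P_i\in\mathcal P_{\eta_i}$, and write $P_i=\|H_i\|^2$. Along a subsequence, $P_i\to q(\cdot-a)$ for some $a$, so $M_{P_i}\to Q(\cdot-a)$. The maps $H_i$ are bounded, so we may assume that they converge. By Item~\ref{it:unique} of Lemma~\ref{lem:forms}, the limit is $\sqrt c\,\ell(\cdot-a)^2e'$ for a unit vector $e'$. Composing the $H_i$ with an orthogonal map that sends $e'$ to $e$ proves the claim.

\paragraph{Step 2: the cells.}
Fix an open set $W\supset K$ and $r\in(0,1]$ such that the $3r$-neighborhood of $W$ lies in $U$. Fix $\eta$, write $\rho_j=\rho_{f_j}$, and define
$$s_j(x)=\min\Bigl\{r,\ \inf_{x'\in U}\Bigl(\frac{\rho_j(x')}{\eta}+\|x-x'\|\Bigr)\Bigr\}.$$
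This function is $1$-Lipschitz. It is positive on $W$, because $\rho_j$ is continuous and positive. For $x\in W$ and $s=s_j(x)$, the definition gives
\begin{align}
&\rho_j\ge\eta s/2\ \text{ on }B(x,s/2),\label{eqn:nondeg}\\
&\text{if $s<r$, there is a point $x'$ with $\|x'-x\|\le2s$ and $\rho_j(x')\le2\eta s$.}\label{eqn:anchor}
\end{align}
If $c>0$, put $\xi_j=\partial^3f_j/(24c)$, so that $\xi_j\to\ell$ in $C^1(U)$, and define the model
$$M_{j,x}(z)=\sqrt c\,\bigl(\ell(z-x)+\xi_j(x)\bigr)^2e.$$
If $c=0$, put $M_{j,x}=0$. Let $E_j(x)$ be the infimum of $\sup_{z\in\cB_x}[G-M_{j,x}]_{z,s_j(x)}$ over all roots $G$ of $f_j$ on $\cB_x=B(x,s_j(x)/4)$ with values in $\R^N$. Here $N$ is the bound from Corollary~\ref{cor:compact} for maps into $\R^m$, and $E_j(x)=\infty$ if there is no such root.

\paragraph{Step 3: roots on the cells.}
We claim that
\begin{equation}\label{eqn:cell}
\limsup_{j\to\infty}\ \sup_{x\in W}E_j(x)\le\omega(\eta).
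\end{equation}
Pass to a subsequence and choose $x_j\in W$ so that $E_j(x_j)$ tends to the left side of \eqref{eqn:cell}. We may assume that $x_j\to\bar x$ and that $t_j:=s_j(x_j)\to t$. Let $F_j=(f_j)_{x_j,t_j}$. There are two cases.

If $t>0$, then $F_j$ converges in $C^4(B_1)$ to the translate $P=q(\cdot+\bar x/t)$. In this case, put $H=M_P$, so that $\|H\|^2=P$.

If $t=0$, then the domains of the $F_j$ exhaust $\R^n$, and $\nabla^4F_j\to\nabla^4q$ uniformly. By \eqref{eqn:anchor}, we have $\rho_{F_j}(a_j)\le2\eta$ at points with $\|a_j\|\le2$. Taylor expansion at $a_j$ shows that a subsequence of $F_j$ converges, in $C^4$ on bounded sets, to a polynomial $P\in\mathcal P_\eta$. In this case, let $H$ be any of the maps in the definition of $\omega(\eta)$ for this $P$.

In both cases, \eqref{eqn:nondeg} gives $\rho_P\ge\eta/2$ on $B_{1/2}$, so $P$ has no degenerate point there. By Corollary~\ref{cor:compact}, the functions $F_j$ have roots on $B_{1/4}$ that converge to $H$ in $C^2$. The rescaled models $t_j^{-2}M_{j,x_j}(x_j+t_j\,\cdot)$ converge to $M_P$, because $\xi_j(x_j)/t_j=\partial^3F_j(0)/(24c)$ when $c>0$. Hence $\lim_jE_j(x_j)\le\|H-M_P\|_{C^2(B_1)}$. Taking the infimum over $H$ proves \eqref{eqn:cell}.

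\paragraph{Step 4: gluing.}
Let $x,z\in W$ with $z\in\cB_x$. We claim that
\begin{equation}\label{eqn:agree}
[M_{j,x}-M_{j,z}]_{z,s_j(z)}\to0\qquad\text{as $j\to\infty$, uniformly in $x$ and $z$.}
\end{equation}
This is trivial if $c=0$. If $c>0$, we may write
$$M_{j,x}=\sqrt c\,\bigl(\ell(\cdot-z)+\xi_j(z)+d\bigr)^2e,\qquad d=\xi_j(x)-\xi_j(z)-\ell(x-z).$$
Since $\xi_j\to\ell$ in $C^1$, we have $d=o(1)\,s_j(z)$. Moreover, $|\xi_j(z)|/s_j(z)$ is bounded independently of $z$ and of large $j$. This is clear if $s_j(z)=r$. Otherwise, it follows from \eqref{eqn:anchor} and the bound on $\nabla\xi_j$. Expanding the square gives \eqref{eqn:agree}.

Choose roots on the cells that attain $E_j(x)$ to within $1/j$. Apply Lemma~\ref{lem:glue}, with $H=M_{j,z}$ at the point $z$. By \eqref{eqn:cell} and \eqref{eqn:agree}, we obtain roots $G_j$ of $f_j$ on $W$ with
$$\sup_{z\in W}\,[G_j-M_{j,z}]_{z,s_j(z)}\le C\omega(\eta)+o(1).$$
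The $2$-jet of $M_{j,z}$ at $z$ converges uniformly to that of $Q$, and $s_j\le1$. Therefore
$$\limsup_{j\to\infty}\|G_j-Q\|_{C^2(W)}\le C\omega(\eta).$$
Neither $W$ nor the number of components of $G_j$ depends on $\eta$. Letting $\eta\to0$ along a diagonal sequence completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:line}}

Since $(S_0)$ holds, Proposition~\ref{prop:ravine} and Lemma~\ref{lem:quartic} are available for $n=1$.

\paragraph{Step 1: quadratic maps.}
Let $Q(u)=\sqrt c\,u^2e$, and let nonnegative functions $f_j$ converge to $cu^4$ in $C^4(B_2)$. We claim that they have roots on $B_1$ that converge to $Q$ in $C^2$. If $c=0$, multiply $f_j$ by a cutoff and apply Theorem~\ref{thm:roots}. If $c>0$, then Lemma~\ref{lem:quartic} handles the indices with $D(f_j)=\emptyset$.

For the remaining indices, pick $p_j\in D(f_j)$, and note that $p_j\to0$. Integrating $f_j^{(4)}=24c\,(1+o(1))$ from $p_j$ gives, uniformly in $u$,
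$$f_j^{(i)}(u)=\frac{24c}{(4-i)!}(u-p_j)^{4-i}(1+o(1)),\qquad i=0,1,2.$$
Hence for $u\ne p_j$, the function $g_j=\sqrt{f_j}$ satisfies
$$g_j=\sqrt c\,(u-p_j)^2(1+o(1)),\qquad g_j'=2\sqrt c\,(u-p_j)(1+o(1)),$$
$$g_j''=\frac{f_j''}{2f_j^{1/2}}-\frac{(f_j')^2}{4f_j^{3/2}}=2\sqrt c+o(1).$$
For fixed large $j$, the same computation with $u\to p_j$, and with $f_j^{(4)}(p_j)/24$ in place of $c$, shows that $g_j''$ has a limit at $p_j$. Thus $g_j$ is $C^2$, and $g_je\to Q$ in $C^2$.

\paragraph{Step 2: analytic maps.}
Let $H$ be analytic near $0$, and let $f_j\to\|H\|^2$. By Proposition~\ref{prop:ravine}, we may assume that $H(0)=H'(0)=0$. If $H\equiv0$, then Step 1 applies after rescaling. Otherwise, fix $r_0\in(0,1]$ such that $H(u)\neq0$ for $0<|u|\le2r_0$ and $f_j\to\|H\|^2$ in $C^4(B_{2r_0})$. Let $Q(u)=\frac12H''(0)u^2$, and fix $\varepsilon>0$.

By Step 1, every nonnegative function sufficiently close to $\|Q\|^2$ in $C^4(B_2)$ has a root within $\varepsilon$ of $Q$ in $C^2(B_1)$. As $r\to0$, the maps $r^{-2}H(r\,\cdot)$ converge to $Q$ with all derivatives. We can therefore fix $r<r_0$ such that, for all large $j$, the function $f_j$ has a root $G_j^{\rm in}$ on $B_r$ with $[G_j^{\rm in}-H]_{u,r}\le2\varepsilon$ for all $u\in B_r$. On the set $r/4<|u|<2r_0$, the roots $G_j^{\rm out}=\sqrt{f_j}\,H/\|H\|$ converge to $H$ in $C^2$.

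Every interval $B(x,r/4)$ with $|x|<r_0$ lies in one of these two domains. Lemma~\ref{lem:glue} with $s\equiv r$ yields roots $G_j$ with $\limsup_j\|G_j-H\|_{C^2(B_{r_0})}\le C\varepsilon$. Letting $\varepsilon\to0$ along a diagonal sequence completes the proof. \qed

\section{Examples}

We now give the two counterexamples and deduce Theorem~\ref{thm:main}. The proofs of Theorems~\ref{thm:space} and~\ref{thm:holder} appear in Appendix~\ref{sec:appendix}.

\subsection{Alternating ravines in three dimensions}

Fix a smooth function $\chi\colon\R\to[0,1]$ that is compactly supported in $(-1/4,1/4)$ and equals one near zero. For $j\geq1$, set $z_j=2^{-j}$, $\delta_j=2^{-j^2}$, and
$$P_j(x,y,z)=\begin{cases}\bigl(x^2+y^2-\delta_j(z-z_j)\bigr)^2&\text{if $j$ is even},\\[2pt] \bigl(x^2-y^2-\delta_j(z-z_j)\bigr)^2+4x^2y^2&\text{if $j$ is odd}.\end{cases}$$
With $b=(x^2+y^2)^2$, define
\begin{equation}\label{eqn:space}
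f=b+\sum_{j\ge1}\chi\bigl(2^j(z-z_j)\bigr)\,(P_j-b).
\end{equation}
Near the point $(0,0,z_j)$, the function $f$ has the ravine $\delta_j(z-z_j)=x^2+(-1)^jy^2$. Elliptic and hyperbolic ravines thus alternate as they approach the origin.

\begin{theorem}[No $C^2$ decomposition in $\R^3$]\label{thm:space}
The function \eqref{eqn:space} is nonnegative and $C^\infty$ on $\R^3$. On no neighborhood of the origin is it a finite sum of squares of $C^2$ functions.
\end{theorem}

\subsection{A H\"older barrier in the plane}

Stengle's sextic \cite{stengle} is the polynomial $T(X,Y)=Y^3+(X^2-Y^3-Y)^2$. We rescale it with unequal weights:
$$T_\sigma(x,y)=\sigma^6\,T\bigl(\sigma^{-3/2}x,\sigma^{-1}y\bigr)=\sigma^3y^3+(x^2-y^3-\sigma^2y)^2 .$$
Fix a smooth function $\zeta\colon\R^2\to[0,1]$ that is compactly supported in $B_{1/4}$ and equals one on $B_{1/8}$. With $w_j=(2^{-j},0)$, $a_j=2^{-j^2}$, and $\sigma_j=2^{-j^3}$, define
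\begin{equation}\label{eqn:holder}
f(w)=\sum_{j\ge1}a_j\,\zeta\bigl(2^j(w-w_j)\bigr)\,T_{\sigma_j}(w-w_j).
\end{equation}

\begin{theorem}[No $C^{2,\alpha}$ decomposition in $\R^2$]\label{thm:holder}
The function \eqref{eqn:holder} is nonnegative and $C^\infty$ on $\R^2$. If $\alpha\in(1/2,1]$, then on no neighborhood of the origin is it a finite sum of squares of $C^{2,\alpha}$ functions.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

The case $(n,k)=(2,2)$ is Theorem~\ref{thm:plane}. The case $n=1$ follows from Bony's theorem \cite{bony} that a nonnegative $C^{2k}$ function on an interval is a sum of two squares of $C^k$ functions.

For $k=1$, the Fefferman--Phong theorem \cite{fp,guan} states that a nonnegative function on $\R^n$ with bounded derivatives up to order four is a sum of $N(n)$ squares of $C^{1,1}$ functions. Applying it after a cutoff gives such a decomposition on every ball. To pass to all of $\R^n$, take a smooth partition of unity $\sum_\nu\psi_\nu^2=1$ whose compact supports fall into finitely many families of disjoint sets. Multiply the local decompositions by the $\psi_\nu$, and add them within each family.

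In every other case, either $n\ge3$ and $k\ge2$, or $n=2$ and $k\ge3$. In the first case, the function \eqref{eqn:space}, viewed as a function on $\R^n$, is a counterexample by Theorem~\ref{thm:space}. In the second case, the function \eqref{eqn:holder} is a counterexample by Theorem~\ref{thm:holder}, since $C^3$ functions are locally $C^{2,1}$. \qed

\appendix

\section{Proofs for the examples}\label{sec:appendix}

\subsection{Proof of Theorem~\ref{thm:space}}

The cutoffs in \eqref{eqn:space} have disjoint supports. Hence at each point, $f$ is a convex combination of $b$ and a single $P_j$, and so $f\ge0$. The identity $(x^2-y^2)^2+4x^2y^2=b$ shows that the coefficients of $P_j-b$ are $O(\delta_j)$. On bounded sets, the $j$th term of \eqref{eqn:space} therefore has $C^k$ norm $O(2^{jk}\delta_j)$. This is summable for every $k$, so $f$ is $C^\infty$.

Suppose that $f=\|G\|^2$ near the origin for a $C^2$ map $G$. Fix a large $j$ and put $w_j=(0,0,z_j)$. Near $w_j$ we have $f=P_j$, and in particular $f(0,0,z)=\delta_j^2(z-z_j)^2$. Hence $\|\partial_zG(w_j)\|=\delta_j$. For small $t$, the function $f$ vanishes on the two curves
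$$t\mapsto\bigl(t,\,0,\,z_j+t^2/\delta_j\bigr)\qquad\text{and}\qquad t\mapsto\bigl(0,\,t,\,z_j+(-1)^jt^2/\delta_j\bigr),$$
which lie in the ravine. So $G$ vanishes on them too. Differentiating $G$ twice along each curve at $t=0$ gives
$$\partial_x^2G(w_j)=-\frac2{\delta_j}\partial_zG(w_j),\qquad \partial_y^2G(w_j)=-(-1)^j\frac2{\delta_j}\partial_zG(w_j).$$
Thus $\|\partial_x^2G(w_j)\|=2$ and $\partial_y^2G(w_j)=(-1)^j\partial_x^2G(w_j)$. Letting $j\to\infty$ through even and then through odd values yields
$$\|\partial_x^2G(0)\|=2\qquad\text{and}\qquad\partial_x^2G(0)=\partial_y^2G(0)=-\partial_x^2G(0),$$
which is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:holder}}

Clearly $T\ge0$ when $Y\ge0$. When $Y<0$, we have $(X^2-Y^3-Y)^2\ge Y^2(1+Y^2)^2\ge|Y|^3$. So $T$ is nonnegative, and hence so is $f$. The coefficients of $T_\sigma$ are bounded for $\sigma\le1$, so the $j$th term of \eqref{eqn:holder} has $C^k$ norm $O(2^{jk}a_j)$. Thus $f$ is $C^\infty$. The terms have disjoint supports.

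Suppose that $f=\|G\|^2$ near the origin for a map $G$ of class $C^{2,\alpha}$ with $\alpha>1/2$. Define
$$H_j(X,Y)=a_j^{-1/2}\sigma_j^{-3}\,G\bigl(w_j+(\sigma_j^{3/2}X,\ \sigma_jY)\bigr).$$
On any bounded set, $\|H_j\|^2=T$ for all large $j$. Since $\partial_xG$ is $C^{1,\alpha}$, Taylor's theorem shows that on bounded sets, $\partial_XH_j$ differs from an affine function of $(X,Y)$ by
$$O\bigl(a_j^{-1/2}\sigma_j^{-3/2}\sigma_j^{1+\alpha}\bigr)=O\bigl(2^{j^2/2-(\alpha-1/2)j^3}\bigr)=o(1).$$
Integrating in $X$, we find vectors $A_j,A_j',E_j$ such that, uniformly on bounded sets,
$$H_j(X,Y)=H_j(0,Y)+X(A_j+YA_j')+X^2E_j+o(1).$$
Evaluating at $X\in\{0,\pm1\}$ and $Y\in\{0,1\}$ shows that these vectors are bounded. We may therefore assume that they converge to $A,A',E$.

Fix $Y$, and let $Z$ be a limit point of $H_j(0,Y)$. Write $p=Y^3+Y$ and $h(Y)=\|A+YA'\|^2$. Passing to the limit gives, for all $X$,
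$$\|Z+X(A+YA')+X^2E\|^2=T(X,Y)=X^4-2pX^2+p^2+Y^3 .$$
Comparing the even powers of $X$ yields
$$\|E\|=1,\qquad h(Y)+2\dotp{E,Z}=-2p,\qquad \|Z\|^2=p^2+Y^3 .$$
By the Cauchy--Schwarz inequality, $(p+h(Y)/2)^2\le p^2+Y^3$. In other words,
\begin{equation}\label{eqn:final}
(Y^3+Y)\,h(Y)+\tfrac14h(Y)^2\le Y^3\qquad\text{for all }Y\in\R .
\end{equation}
Taking $Y=0$ gives $A=0$, so $h(Y)=\kappa Y^2$ for some $\kappa\ge0$. Then \eqref{eqn:final} reads $(\kappa-1)Y^3+O(Y^4)\le0$ for small $Y$ of both signs, which forces $\kappa=1$. But for $\kappa=1$ and $Y=1$, the inequality \eqref{eqn:final} asserts that $9/4\le1$. This contradiction completes the proof. \qed

\end{document}
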